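\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\hlt}[1]{\textbf{#1}}
\newcommand{\ev}[2]{\llbracket #1,#2\rrbracket}
\newcommand{\sid}[2]{\langle #1,#2\rangle}
\newcommand{\quoted}[2]{\smallskip\noindent\textbf{#1.} \emph{#2}\smallskip}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1.}}
\def\Trop{\mathbb T}
\def\Bool{\mathbb B}
\def\Mn{\mathcal M_n}
\def\Sn{\operatorname{S}_n}
\def\Alt{\operatorname{A}}
\def\Aut{\operatorname{Aut}}
\def\sep{\operatorname{sep}}
\def\cC{\mathcal C}
\def\cX{\mathcal X}
\def\e{\varepsilon}
\def\gm{\gamma}
\def\dl{\delta}
\def\Ex{\mathbb E}

\title[Quasipolynomial identities and word separation]
{Quasipolynomial identities of Boolean matrices\\[2mm] and word separation}
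\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the monoid of $n\times n$ Boolean matrices satisfies a nontrivial semigroup identity of quasipolynomial length. Consequently, separating two words of length $m$ may require $\exp((\ln m)^c)$ states, even for nondeterministic automata. The main step uses the tropical rank of long products to pass from Boolean matrices to permutations. The result extends to tropical matrices for which the weight of a closed walk is determined by its base node and its label.
\end{abstract}

\maketitle

\section*{Introduction}

The Boolean semiring $\Bool=\{-\infty,0\}$ is the smallest subsemiring of the max-plus semiring $\Trop=\mathbb R\cup\{-\infty\}$. Matrices over $\Bool$ describe nondeterministic automata, and matrices over $\Trop$ describe their weighted counterparts. The monoid $\Mn(\Bool)\subset\Mn(\Trop)$ contains all transformations of an $n$-element set, and in particular the symmetric group $\Sn$.

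Izhakian and Merlet \cite{IM} showed that $\Mn(\Trop)$ satisfies a semigroup identity, of length $e^{O(n^2)}$. As they explain, the length of identities is the subject of an old question on automata, due to Goral\v c\'ik and Koubek \cite{GK}: how many states $\sep(m)$ does a deterministic automaton need to tell apart two given words of length $m$? An identity of length $m$ for $\Mn(\Bool)$ is a pair of words that no automaton with $n$ states separates.

The upper bound on $\sep(m)$ has been lowered to $m^{1/3+o(1)}$ by Chase \cite{Chase}, and recently to $m^{1/4+o(1)}$ \cite{Bathie}. In the other direction, the identity $a^{n}=a^{n+\operatorname{lcm}(1,\dots,n)}$ for transformations leads to a lower bound of order $\ln m$, long conjectured to be sharp; see \cite{BKSS,DESW} for background. Xu and Regan \cite{XR} found identities of length $e^{O(n/\ln n)}$ for $\Sn$, which give the lower bound $(1-o(1))\ln m\ln\ln m$ for permutation automata. According to \cite{Bathie}, the same bound for all deterministic automata is announced in \cite{HHKK}. All these identities have length $\exp(n^{1-o(1)})$. We show that far shorter ones exist.

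\quoted{Theorem \ref{thm:main}}{There is a constant $C$ such that $\Mn(\Bool)$ satisfies a nontrivial semigroup identity of length at most $\exp((\ln n)^C)$, for all large $n$.}

\quoted{Corollary \ref{cor:sep}}{There is $c>0$ such that, for all large $m$, some two distinct binary words of length $m$ are not separated by any automaton, deterministic or not, with at most $\exp((\ln m)^c)$ states.}

\noindent
Thus $\sep(m)$ exceeds every power of $\ln m$. This also refutes a conjecture of Karpova and Shur \cite[Conjecture 15]{KS}, which implies a polylogarithmic bound for permutation automata (cf.\ \cite[\S5]{XR}).

Call a pair of tropical matrices \hlt{single-valued on cycles} if closed walks with the same base node and the same label have the same weight. Pairs of Boolean, of triangular, or of invertible matrices have this property, as do trim polynomially ambiguous automata.

\quoted{Theorem \ref{thm:trop}}{There is a nontrivial identity of length $\exp((\ln n)^{O(1)})$ that holds for every pair $A,B\in\Mn(\Trop)$ which is single-valued on cycles.}

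As in \cite{IM}, we rely on Shitov's idea \cite{Shitov} of factoring a word in $A,B$ through a smaller dimension, and we control the factorization by the tropical rank. The induction in \cite{IM} lowers the dimension by one at each step, so it cannot give a subexponential length. We replace it by an induction with $O(\ln^2n)$ steps. It ends with \hlt{Hall matrices}, that is, Boolean matrices which contain a permutation matrix.

\quoted{Theorem \ref{thm:Hall}}{There is a word $\omega$ of length $e^{O(\ln^4n)}$ such that, for all $A,B\in\Mn(\Bool)$, one has $\omega\ev AB=PQ$, where $QAP$ and $QBP$ are Hall matrices of size at most $n$.}

\quoted{Theorem \ref{thm:Sn}}{The group $\Sn$ satisfies a nontrivial semigroup identity of length $\exp((\ln n)^{O(1)})$.}

\noindent
The proof of the first result is elementary and probabilistic. Its dichotomy between permutations and loss of rank is in the spirit of Protasov and Voynov \cite{PV}, and its cutting and restarting of a fixed word resembles the hitting sets of Hoza and Zuckerman \cite{HZ}. The second result is the analogue without inverses of the group laws of Kozma and Thom \cite{KT}. Like them, we use random words, a balanced tree, and the theorem of Helfgott and Seress \cite{HS}, hence the classification of finite simple groups. Their commutators are not available in a semigroup, and we replace them by programs in the sense of Maurer and Rhodes \cite{MR} and Barrington \cite{Bar}.

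Section \ref{sec:pre} fixes notation and lists the results we quote. Section \ref{sec:rank} studies ranks of long products, and Section \ref{sec:perm}, which is independent of it, treats permutations. Section \ref{sec:id} combines the two.

\section{Preliminaries}\label{sec:pre}

Throughout, $n$ is sufficiently large. A quantity is \hlt{moderate} if it is at most $\exp((\ln n)^{O(1)})$. In each statement, the constants implicit in the conclusion depend only on those implicit in the hypotheses.

\subsection{Semigroup identities}
An \hlt{identity} $\sid uv$ is a pair of distinct words. Ours always satisfy $|u|=|v|$, and this number is their length. Words never contain inverses. For $w\in\{a,b\}^*$, we write $w\ev AB$ for its value at $a=A$, $b=B$, and $w[u,v]$ for the word obtained by substituting words $u,v$. Substituting pairwise distinct words of a common length for the letters keeps distinct words distinct.

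The \hlt{times} of a word $w$ are $0,\dots,|w|$, and $w[i,j]$, for integers $i\le j$, is the factor between times $i$ and $j$.

\subsection{Matrices, digraphs and automata}
An \hlt{automaton} over an alphabet $\Sigma$ assigns to each letter a Boolean matrix indexed by a set of nodes. We view it as a digraph with labeled arcs, and identify a word with its matrix. By the entries of a Boolean matrix we mean those different from $-\infty$. So $w$ has the entry $(p,q)$ when it labels a walk from $p$ to $q$. We write $F\cdot w$ for the set of ends of the walks labeled $w$ that start in $F$, and $\gm(i)$ for the node of a walk $\gm$ at time $i$. For tropical matrices the arcs also carry weights, and an entry of $w\ev AB$ is the maximal weight of a corresponding walk. Strongly connected components are called s.c.c.'s.

The \hlt{tropical rank} of a Boolean matrix, below simply its rank, is the largest size of a square submatrix containing exactly one permutation. A \hlt{frame} for $w$ is a sequence of walks $\gm_1,\dots,\gm_k$ labeled $w$ such that, for $i\le j$ and $y<x$, the factor $w[i,j]$ labels no walk from $\gm_x(i)$ to $\gm_y(j)$. Taking $i=j$, we see that these walks occupy distinct nodes at each time.

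\begin{lemma}\label{l:frame}
The rank of $w$ is the largest size of a frame for $w$. In particular, it is at most the rank of any factor of $w$.
\end{lemma}

\begin{proof}
A matrix with full diagonal contains no other permutation exactly when its off-diagonal entries form an acyclic digraph, that is, when it can be reordered to be upper triangular. Walks realizing the diagonal of such a submatrix form a frame, since a forbidden walk would give an entry below the diagonal. Conversely, the ends of a frame index such a submatrix.
\end{proof}

The next lemma is a simple Boolean form of the expansions in \cite{MNS,IM}.

\begin{lemma}\label{l:cycles}
Let $S$ be a Boolean matrix of size at most $n$, and $X=S^{n^2}$. Let $Z$ be a set of nodes which contains a cycle of every s.c.c.\ of $S$ that has one. Then $X^2=PQ$, where $P$ consists of the columns, and $Q$ of the rows, of $X$ indexed by $Z$.
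\end{lemma}

\begin{proof}
Clearly $PQ\le X^2$. A walk of length $2n^2$ meets an s.c.c.\ that has a simple cycle inside $Z$, say of length $c$ and through a node $t$. Insert $c$ copies of a closed walk through $t$. Then shorten the parts before and after one visit to $t$ to lengths less than $nc$, keeping their lengths modulo $c$. Copies of the cycle, inserted at $t$, restore the length $2n^2$. The new walk has the same ends and lies in $Z$ at time $n^2$.
\end{proof}

We allow matrices of size $0$; a product through size $0$ is the zero matrix.

\subsection{Word separation}
With initial and final nodes specified, an automaton \hlt{separates} two words if it accepts exactly one of them. Acceptance depends only on the matrix of the word. Hence no automaton with at most $n$ nodes separates the two sides of an identity of $\Mn(\Bool)$.

\subsection{Finite groups}\label{ssec:groups}
Put $K=n^{1+\log_2n}$. A nonabelian simple group is \hlt{small} if its order is at most $K$, and \hlt{large} if it is an alternating group $\Alt_m$, $m\le n$, that is not small. In both cases it is \hlt{admissible}. The diameter of a group is the maximum of the diameters of its connected Cayley graphs. We use the following known facts.

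\begin{enumerate}
\item[(G1)] A nonabelian finite simple group $T$ is $2$-generated, so $|\Aut T|\le|T|^2$, and each of its elements is a commutator \cite{LOST}. At most two such groups have a given order. For $m>6$, $\Aut\Alt_m=\operatorname S_m$.
\item[(G2)] A primitive group $P$ of degree at most $n$ either has order at most $K$, or satisfies $\Alt_m^r\le P\le\operatorname S_m\wr\operatorname S_r$ with $5\le m\le n$ and $r\le\log_2n$ \cite{Mar}. Hence $P$ has $O(\ln^2n)$ chief factors, each of them elementary abelian of order at most $K$ or a power of an admissible group.
\item[(G3)] Transitive groups of degree at most $n$ have moderate diameter \cite{HS}. The diameter of a product $T_1\times\dots\times T_k$ of nonabelian simple groups is bounded by a fixed polynomial in $k$, $\max\ln|T_i|$ and the largest diameter of a $T_i$ \cite{BS,Dona}. Hence a product of moderately many admissible groups has moderate diameter.
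\item[(G4)] A subdirect product of nonabelian simple groups is isomorphic to the product of some of them. If it is not the full product, its projection on some two factors is the graph of an isomorphism.
\end{enumerate}

\section{Ranks of long products of matrices}\label{sec:rank}

In this section automata have at most $n$ nodes, and the alphabet $\Sigma\ni a,b$ has $M=n^{130}$ letters. Random words have independent uniform letters. We set
\begin{gather*}
\dl=10^{-4},\qquad \e=\dl^2/4,\qquad L_0=n^5M,\qquad L_1=n^5L_0,\qquad \theta=L_1^{-3},\\
\Lambda=8n^2M/\theta,\qquad L_2=L_1\Lambda^{\lceil200\ln n\rceil},\qquad L_3=L_2^6=n^{O(\ln n)}.
\end{gather*}
A \hlt{clique} is a nonempty set $C$ of nodes such that for all $p,q\in C$, possibly equal, some letter labels an arc from $p$ to $q$.

\subsection{One clique}
Fix a clique $C$ with $m$ nodes. In this subsection, walks and matrices are those of the automaton restricted to $C$.

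We call $C$ \hlt{wide} if a random word of length $L_2$ has rank greater than $(1-\e)m$ with probability at least $1-\e$. The same then holds for shorter words. Suppose that $C$ is wide, and fix a largest frame for each word of length $L_2$. Its expected size is at least $(1-2\e)m$. A node is \hlt{good} if it starts a walk of the frame with probability at least $1-\dl$, and also ends one with probability at least $1-\dl$. At most $4\e m/\dl=\dl m$ nodes are not good. For a set $F$ of good nodes and a random word $w$ of any length at most $L_2$,
\begin{equation}\label{eq:persist}
\Ex|F\cdot w|\ge(1-\dl)|F|.
\end{equation}
These notions are invariant under reversal of time.

Let $d(w)$ be the largest number of good nodes which $w$ joins to a single node, or to which it joins a single node. The word $w$ is \hlt{thin} if $d(w)\le1$.

\begin{lemma}\label{l:thin}
If $C$ is wide, a random word of any given length at most $L_1$ is thin with probability greater than $1-\theta$.
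\end{lemma}

\begin{proof}
Let $k_i$ be the largest $k$ such that $\Pr(d(w)\ge k)\ge\theta$ for random words of some length $\ell\le L_1\Lambda^i$. We show that $k_i\ge2$ implies $k_{i+1}>1.01k_i$, for $i<\lceil200\ln n\rceil$. Since $k_i\le n$, this forces $k_0\le1$.

Put $k=k_i\ge2$ and $k'=1.01k$, and suppose that $k_{i+1}\le k'$. Reversing time if necessary, there is a node $p^*$ such that $p^*\cdot w$ contains $k$ good nodes with probability at least $\theta/2n$, when $|w|=\ell$.

Let $w_1,w_2$ be independent random words of length $L_1\Lambda^{i+1}/2$, and let $p$ be good. Follow the set of nodes reached from $p$ while $w_1$ is read, in blocks of length $\ell+1$. If the set is nonempty, then after the next block it contains $k$ good nodes with probability at least $\theta/(2nM)$, the first letter being used to reach $p^*$. There are at least $\Lambda/4$ blocks, and by \eqref{eq:persist} the set stays nonempty with probability at least $1-\dl$. So some block succeeds with probability at least $1-2\dl$. Applying \eqref{eq:persist} after the first success gives $\Ex|p\cdot w_1|\ge(1-3\dl)k$. Thus the number $e(w_j)$ of entries of $w_j$ in good rows has expectation at least $(1-4\dl)km$.

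Consider the event that $d(w_1),d(w_2),d(w_1w_2)\le k'$ and that $w_1w_2$ has rank greater than $(1-\e)m$. It fails with probability at most $3\theta+\e$. Moreover $e(w_j)\le k'm$ when $d(w_j)\le k'$, and $e(w_j)\le m^2$ always. Hence the failure contributes at most $2\theta m^2+2k'm(3\theta+\e)\le\dl km$ to $\Ex(e(w_1)+e(w_2))$. We may therefore fix $w_1,w_2$ in this event with
\[
e(w_1)+e(w_2)\ge(2-9\dl)km.
\]

From a largest frame for $w_1w_2$, keep the walks which are at good nodes at the beginning, the middle and the end. At least $(1-4\dl)m$ remain. The words $w_1,w_2$ induce relations $E_1,E_2$ on these walks. Both are reflexive and contained in the order of the frame, and all their in- and out-degrees are at most $k'$. Deleting the other columns, and then the other rows, loses at most $8\dl mk'$ of the entries counted by $e(w_j)$. So $|E_1|+|E_2|\ge1.99km$.

We count the triples with $(x,y)\in E_1$ and $(y,z)\in E_2$. Since $\alpha\beta\ge k'(\alpha+\beta)-k'^2$ for $\alpha,\beta\le k'$, summing over $y$ gives at least $1.99kk'm-k'^2m\ge0.98k^2m$ triples. On the other hand, for fixed $x$, both $y$ and $z$ are among the at most $k'$ kept walks whose end is reached from the start of $x$ by $w_1w_2$, and $y\le z$. This gives at most $mk'(k'+1)/2<0.77k^2m$ triples, a contradiction.
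\end{proof}

Call $H\subseteq C$ \hlt{dense} if $|H|\ge0.99m$.

\begin{lemma}\label{l:spread}
Let $C$ be wide, $\ell\ge0$, and $n^4(nM+\ell)\le L\le L_2$. With probability at least $1-e^{-n}$, a random word $w$ of length $L$ has the following property. For every dense $H$ and every $p$ with $p\cdot w\ne\emptyset$, there are at least $0.95L$ times $i<L$ at which $p\cdot w[0,i]$ contains a node $q\in H$ with $q\cdot w[i,i+\ell]\ne\emptyset$ (in particular $i+\ell\le L$).
\end{lemma}

\begin{proof}
Fix $H$, call such a time a hit for $p$, and put $\lambda=n(nM+\ell)$. At each time, all but $0.01m$ walks of a frame are in $H$. Averaging over starting nodes, we find $p^*$ whose expected number of hits at times $i<\lambda$ is at least $(0.99-2\e)\lambda$.

Now fix $p$, and cut $w$ into periods of length $\lambda'=nM+\lambda+\ell$ and a remainder. There are at least $n^2$ periods. Whatever the past, with probability at least $1-e^{-n}$ the set reached from $p$ becomes empty or contains $p^*$ within the first $nM$ steps of a period. Define the loss of a period to be $0$ if the set is empty at its end, and otherwise $\lambda'$ minus the number of hits witnessed inside it. The conditional expectation of the loss is at most $0.02\lambda'$. By Azuma's inequality, the total loss exceeds $0.04L$ with probability $e^{-\Omega(n^2)}$. A union bound over $p$ and $H$ completes the proof.
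\end{proof}

Together, the two lemmas allow any long walk to be rerouted through a prescribed dense set.

\begin{lemma}\label{l:reroute}
Let $C$ be wide. With probability at least $1-1/n$, a random word $w$ of length $L_1$ has the following property. For every dense set $H$ of good nodes and every walk $\gm$ labeled $w$, there are at least $0.89L_1$ times $i<L_1$ at which some walk labeled $w$, with the same ends as $\gm$, is in $H$.
\end{lemma}

\begin{proof}
Cut $w$ into $n^5$ blocks of length $L_0$. With the stated probability, all factors of $w$ are thin, each block satisfies Lemma \ref{l:spread} and its time reversal with $\ell=0$, and $w$ satisfies Lemma \ref{l:spread} with $\ell=2L_0$.

Let $p=\gm(0)$. For a time $i>0$ not in the last block, let $j\ge i$ be the end of its block. For at least $0.89L_1$ such times there are $f,f'\in H$ with
\[
f\in p\cdot w[0,i],\qquad f\cdot w[i,i+2L_0]\ne\emptyset,\qquad \gm(j)\in f'\cdot w[i,j].
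\]
It suffices to show that $f=f'$. The sets reached from $f$ and from $\gm(j)$ both survive through the next block, so both meet $H$ at some common time $k$ of that block. They are contained in $p\cdot w[0,k]$, which has at most one good node. Hence they share a node. The thin word $w[i,k]$ joins both $f$ and $f'$ to this node, so $f=f'$.
\end{proof}

We call $C$ \hlt{dispersing} if, for all distinct $t_1,t_2\in C$ and all $S\subseteq C$ with $|S|\ge(1-\dl)|C|$, some letter joins $t_1,t_2$ respectively to two distinct nodes of $S$, and some letter joins two distinct nodes of $S$ respectively to $t_1,t_2$.

\begin{lemma}\label{l:perm}
On a wide dispersing clique, every letter is a permutation matrix.
\end{lemma}

\begin{proof}
As $\theta<M^{-2}$, all words of length $2$ are thin. If a letter had two entries in one row, a second letter would carry them to two distinct good nodes, which is impossible. The same holds for columns, so the letters are partial permutations. If one of them had an empty row, the unique walk from a given node would die within any two further steps with probability at least $M^{-2}$. A random word of length $L_2$ would then have rank $0$ with probability close to $1$, and $C$ would not be wide.
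\end{proof}

\subsection{Merging cliques}
A \hlt{structure} on an automaton is a partition of its nodes into cliques and a set $\Pi$, such that every letter contains a permutation of $\Pi$. Let $\lg$ denote the logarithm to the base $1/(1-\e)$, and put $\beta=3+2\lg n$. The \hlt{cost} of a clique $C$ is $\beta+2\lg|C|$, lowered by $1$ if $C$ is dispersing. It lies between $\beta-1$ and $2\beta-3$. The cost of a structure is the sum of the costs of its cliques.

\begin{proposition}\label{pr:round}
Consider a family of at most $4^{n^2}$ automata, each with a structure. There are words $x$ and $h_z$, $z\in\Sigma$, of length $n^{O(\ln n)}$, with $h_a=a$ and $h_b=b$, such that for each automaton of the family:
\begin{enumerate}
\item[(i)] $x^2=PQ$, where $P$ and $Q$ consist of the columns and rows of $x$ indexed by a set $Z$;
\item[(ii)] the automaton $z\mapsto Qh_zP$ on $Z$ has a structure whose cost is at most $1-1/(4\beta)$ times the original cost.
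\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{l:perm}, we may first move all wide dispersing cliques into $\Pi$.

\step{Step 1: a typical word}
For each automaton, consider the following properties of a word, for all relevant $p,q,k$ and cliques $C$ of the structure:
\begin{itemize}
\item[--] at each length up to $L_3$, labeling a walk from $p$ to $q$;
\item[--] at length $L_2$, having rank at least $k$ within $C$;
\item[--] at length $L_2$, labeling a walk from $C$ to $C$ which visits another clique;
\item[--] at length $L_1$ and for wide $C$, the property of Lemma \ref{l:reroute}.
\end{itemize}
Choose $s$ of length $L_3^3$ so that the frequency of each property among the factors of $sss\cdots$ is within $n^{-6}$ of its probability. A random $s$ will do: changing one letter changes a frequency by at most $L_3/|s|$, so by the bounded differences inequality each requirement fails with probability at most $2\exp(-2L_3n^{-12})$. Put $x=s^{n^2}$.

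\step{Step 2: tracks}
Fix an automaton of the family. In each s.c.c.\ of the matrix $s$ which has a cycle and misses $\Pi$, choose a shortest cycle. Let $Z$ be the union of these cycles and $\Pi$. Lemma \ref{l:cycles} gives (i).

For $t\in Z\setminus\Pi$, fix a walk labeled $s$ from $t$ to its successor $t^+$ on its cycle. Concatenating these walks gives an infinite walk $\gm_t$ from $t$, the \hlt{track} of $t$, with period at most $n|s|$. Frequencies along a track are taken over a period. Computing them over the times $0\le i<|x|$ changes them by a factor within $1\pm1/n$.

Tracks avoid $\Pi$. Otherwise, following the permutations of $\Pi$ in both directions from the meeting point, we would find that some $t$ is in the same s.c.c.\ of $s$ as a node of $\Pi$.

Over each copy of $s$ the tracks form a frame, in a suitable order. To see this, write $t\to t'$ if $t\ne t'$ and $s$ has the entry $(t,t'^+)$. A cycle of this relation would lie in one s.c.c.\ of $s$, hence on one chosen cycle, and would give that cycle a chord. A shortest cycle has no chord, so the relation is acyclic, as required.

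\step{Step 3: the new parts}
A track \hlt{frequents} a clique if it lies there with frequency at least $n^{-3}$. Each track frequents some clique. A clique $C$ \hlt{leads to} $C'$ if, for some $p\in C$, $q\in C'$ and $0\le\ell\le L_2$, a random word of length $\ell$ joins $p$ to $q$ with probability at least $L_2^{-2}$. Two distinct cliques are adjacent if each leads to the other, or if some track frequents both.

Partition this graph into groups, each of which is an isolated vertex or a star with at least two vertices. Assign each chosen cycle to a group containing a clique that its tracks frequent. The nodes assigned to one group form a \hlt{new part}, and empty parts are discarded. Every word contains a permutation of $\Pi$, so the new parts and $\Pi$ will be the required structure once the new parts are cliques.

The matrix $x$ contains a permutation of each new part. Hence, to show that a new part is a clique, or is dispersing, for the matrices $Qh_zP$, it suffices to find the corresponding walks labeled by the words $h_z$ themselves.

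Let $i,j$ be uniform in $\{0,\dots,|x|-1\}$ and let $w$ be a random word of length $L_3$, all independent. Define the random words
\[
h^0=x[0,i]\;x[j,|x|],\qquad h^1=x[0,i]\;w\;x[j,|x|].
\]

\step{Step 4: joining nodes}
Suppose that $\gm_t$ frequents $C$, that $\gm_{t'}$ frequents $C'$, and that $C$ leads to a clique which leads to $C'$. We claim that $h^1$ joins $t$ to $t'$ with probability at least $n^{-41}$.

Choose $p\in C$ and $p'\in C'$ visited by the respective tracks with frequency at least $n^{-4}$. For each $k\le L_3$, there is $q$ such that $\gm_t$ is at $q$, and $k$ steps later at $p$, with frequency at least $n^{-5}$. By Step 1, $x[0,i]\,w[0,k]$ therefore joins $t$ to $p$ with probability at least $n^{-10}/4$. Likewise, $w[k,L_3]\,x[j,|x|]$ joins $p'$ to $t'$ with probability at least $n^{-10}/4$.

Using three connecting letters, we find $1\le\ell\le2L_2+3$ such that a random word of length $\ell$ joins $p$ to $p'$ with probability $\rho\ge M^{-3}L_2^{-4}$. Cut $w$ into $J=\lfloor L_3/\ell\rfloor\ge1/\rho$ blocks of length $\ell$ and a remainder. Let $U$ count the blocks that join $p$ to $p'$. Let $U'\le U$ count those for which, in addition, the part of $h^1$ before the block joins $t$ to $p$ and the part after it joins $p'$ to $t'$. By independence, $\Ex U'\ge J\rho\,n^{-20}/16$. As $U$ is binomial, $\Ex U^2\le2(J\rho)^2$. The claim follows from $\Pr(U'>0)\ge(\Ex U')^2/\Ex U^2$.

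Now let $t,t'$ be in the same new part, and let $C_0$ be the center of its group. The track $\gm_t$ frequents a clique $C$ equal or adjacent to $C_0$. So some track $\gm_{t_1}$ frequents both $C$ and a clique leading to $C_0$: either $\gm_t$ itself, or a track witnessing the adjacency. Choose $t_2$ symmetrically for $t'$. The claim applies to $(t,t_1)$, $(t_1,t_2)$ and $(t_2,t')$. Thus a product of three independent copies of $h^1$ joins $t$ to $t'$ with probability at least $n^{-123}$.

\step{Step 5: isolated cliques}
Let $C$ be isolated, with $m$ nodes, and let its new part $C'$ have $m'$ nodes. The tracks of $C'$ frequent no other clique, so each lies outside $C$ with frequency at most $n^{-2}$.

The time windows of length $L_2$ in which a given one of these tracks is not entirely in $C$ have frequency at most $3n^{-2}$. Otherwise, with frequency at least $n^{-2}$, it would go from $C$ to $C$ through another clique. A random word would label such a walk with probability at least $n^{-2}/2$. Fixing its ends, an outside node, and the time of the visit to that node, we would find a clique adjacent to $C$.

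Hence, apart from a set of frequency at most $4/n$, each window lies in one copy of $s$ and carries a frame of size $m'$ within $C$. By Step 1, a random word of length $L_2$ has rank at least $m'$ within $C$ with probability at least $1-5/n$. So $m'\le m$, and
\begin{equation}\label{eq:dich}
m'\le(1-\e)m\qquad\text{or}\qquad C\text{ is wide.}
\end{equation}

Suppose that $m'>(1-\e)m$. Let $t_1,t_2\in C'$ be distinct, and let $S\subseteq C'$ with $|S|\ge(1-\dl)m'$. At the random time $j$, the tracks that are in $S$ at time $|x|$ occupy on average at least $(1-2\dl)m$ nodes of $C$. The set $H$ of good nodes of $C$ which they occupy with probability at least $0.9$ therefore misses at most $21\dl m$ nodes, and is dense.

Call a time favorable for $t$ if the track of $t$ can be rerouted, inside the current copy of $s$, so as to be in $H$ at that time. Apply Lemma \ref{l:reroute}, through Step 1, to the windows of length $L_1$ that lie in one copy of $s$ and in which the track stays in $C$. Averaging over windows, we see that $i$ is favorable for a given $t\in C'$ with probability at least $0.8$. So with probability at least $0.6$ it is favorable for both $t_1$ and $t_2$. The two nodes of $H$ so obtained are distinct, since otherwise the two tracks could be exchanged inside a copy of $s$, contrary to Step 2. With probability at least $0.8$, both nodes are occupied at time $j$ by tracks bound for $S$. Thus $h^0$ joins $t_1,t_2$ to two distinct nodes of $S$ with probability at least $0.48$. The reversed statement is proved in the same way.

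\step{Step 6: choice of the letters}
For $z\ne a,b$, choose $h_z$ independently, as a copy of $h^0$ or as a product of three copies of $h^1$, with equal probabilities. Steps 4 and 5 give $2^{O(n^2)}$ requirements over the whole family, and each is met by a given $h_z$ with probability at least $n^{-123}/2$. As $M=n^{130}$, some choice meets each of them by some letter. Then all new parts are cliques, and those with $m'>(1-\e)m$ in Step 5 are dispersing.

A star of $k\ge2$ cliques loses at least $k(\beta-1)-(2\beta-3)\ge k/2$ in cost. An isolated clique loses at least $1$. This is clear if $m'\le(1-\e)m$. Otherwise it is wide by \eqref{eq:dich}, so it was not dispersing, and it is replaced by a dispersing clique which is not larger. Since each clique costs less than $2\beta$, (ii) follows.
\end{proof}

\begin{theorem}\label{thm:Hall}
There is a word $\omega\in\{a,b\}^*$ of length $e^{O(\ln^4n)}$ such that, for all $A,B\in\Mn(\Bool)$, one has $\omega\ev AB=PQ$, where $QAP$ and $QBP$ are Hall matrices of size at most $n$.
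\end{theorem}

\begin{proof}
Extend each of the $4^{n^2}$ pairs to an automaton over $\Sigma$, the other letters acting as the identity. The singletons are cliques and form a structure of cost at most $n\beta$. Apply Proposition \ref{pr:round} repeatedly. After $R=O(\ln^2n)$ rounds all costs are below $\beta-1$, so no clique is left and all letters are Hall matrices.

Let $x_r,P_r,Q_r$ be the data of round $r$, and let $\sigma_r$ be its substitution $z\mapsto x_rh_zx_r$. If a word $w$ has the matrix $W$ after that round, then by (i) the word $x_r\sigma_r(w)x_r$ has the matrix $P_rWQ_r$ before it. Start with the empty word, apply this operation for $r=R,\dots,1$, and erase the letters other than $a,b$. The resulting word $\omega$ has length $n^{O(R\ln n)}$ and value $PQ$, where $P=P_1\cdots P_R$ and $Q=Q_R\cdots Q_1$. Since $h_a=a$ and $h_b=b$ in every round, the final matrices of $a$ and $b$ are $QAP$ and $QBP$.
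\end{proof}

\section{Semigroup identities of permutation matrices}\label{sec:perm}

We begin with a form of the usual relation between diameter and mixing.

\begin{lemma}\label{l:mix}
Let $E$ be a finite group with moderate diameter and moderate $\ln|E|$, and let $\alpha\in\Aut E$. Let $e_0=1,e_1,\dots,e_r$ be moderately many elements whose images under the powers of $\alpha$ generate $E$. For every $N$ beyond a moderate bound, there is a distribution on index sequences, depending only on $N$, $r$ and the given bounds, for which
\[
e_{i_0}\,\alpha(e_{i_1})\cdots\alpha^{N-1}(e_{i_{N-1}})
\]
takes each value in $E$ with probability at least $1/(2|E|)$.
\end{lemma}

\begin{proof}
The subgroups generated by the first $k$ images of the list increase strictly with $k$ until they are $\alpha$-invariant, hence equal to $E$. So any $\kappa$ consecutive images generate $E$, for a moderate $\kappa>\log_2|E|$. Cut the positions into blocks of length $\kappa$. In each full block choose one position and its index uniformly, and give all other positions the index $0$.

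Each block contributes a uniform element of a generating list of size $s=\kappa(r+1)$ which contains $1$. Let $f\in\ell^2(E)$ be a unit vector of mean zero. Some translate of $f$ is at distance at least $1$ from $f$, so some element of the list moves $f$ by at least $1/\Delta$, where $\Delta$ is the diameter. The average $\bar f$ of the translates by the list satisfies
\[
1-\|\bar f\|^2=\frac1{2s^2}\sum_{g,g'}\|gf-g'f\|^2\ge(s\Delta)^{-2}.
\]
After moderately many blocks, the distribution is thus within $1/(2|E|)$ of the uniform one in $\ell^2$.
\end{proof}

When $\alpha$ is conjugation by $x$, the product in the lemma, multiplied by $x^N$, is the word $(e_{i_0}x)\cdots(e_{i_{N-1}}x)$. In this section, \hlt{random words} are drawn from these distributions.

\subsection{Computing without inverses}
The letter $D$ always denotes a group $T^k$, with $T$ admissible and $1\le k\le n^2$, viewed as a normal subgroup of $\Aut D$. A coset $Dx\subseteq\Aut D$ is \hlt{transitive} if $x$ permutes the simple factors transitively. Then $Dx^\ell$ is transitive for every prime $\ell>n^2$.

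Let $Y\subset D$ consist of the nontrivial elements of the factors if $T$ is small, and of their $3$-cycles if $T$ is large. This set has moderate size, and $\Aut D$ acts faithfully on it. We encode $g\in\Aut D$ by the truth values of the statements $gyg^{-1}=y'$, for $y,y'\in Y$. A function of moderately many elements is \hlt{easy} if it is computed from these bits by a Boolean circuit of fan-in two and depth $(\ln n)^{O(1)}$.

Products of moderately many elements, inverses, equality tests and case distinctions are easy. So is $g\mapsto g^N$, \emph{with a depth independent of the integer $N$}: compute $g^i$ for $i\le|Y|$, find the length of the cycle of each $y$, and look up $N$ modulo this length.

\begin{lemma}\label{l:transport}
There is a moderate $N$ such that, for every transitive coset $\cC$ of any $D$, every $y\in Y$ and every $j\in\mathbb Z$, there are $h_0,\dots,h_{N-1}\in D$ with
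\[
h_0g\,h_1g\cdots h_{N-1}g=(g^jyg^{-j})\,g^N\qquad\text{for all }g\in\cC.
\]
\end{lemma}

\begin{proof}
Let $T_1$ be the factor containing $y$. Let $H=T_1$ if $T$ is small. Otherwise let $H\le T_1$ be the alternating group on five points which include the support of $y$. Let $E$ be the group of functions $\cC\to D$ generated by the maps $g\mapsto g^ihg^{-i}$, for $h\in H$ and $i\in\mathbb Z$.

For fixed $g$, the subgroups $g^iHg^{-i}$ generate a product of at most $n^3$ admissible groups. In the large case, these are the alternating groups on the connected components formed by the translates of the five-point set. This product, with its indexed generators, is determined up to isomorphism by the automorphism that $g^k$ induces on $T_1$. In the large case it depends only on the lengths of the cycles of that permutation through the five points, and on the relative positions of the points on these cycles. In both cases there are moderately many possibilities.

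Thus $E$ is a subdirect product of moderately many admissible groups, and has moderate diameter by (G3) and (G4). Apply Lemma \ref{l:mix} to the constant functions in $H$ and to the automorphism $(\alpha f)(g)=gf(g)g^{-1}$. Every element of $E$, and in particular $g\mapsto g^jyg^{-j}$, has the form $\prod_{i<N}g^ih_ig^{-i}$.
\end{proof}

Call the functions $(g_1,\dots,g_r)\mapsto g_i^jyg_i^{-j}$, with $y\in Y$ and $j\in\mathbb Z$, \hlt{elementary}. They include the constants in $Y$. The next lemma adapts Barrington's argument \cite{Bar}.

\begin{lemma}\label{l:barr}
If $\cC$ is transitive, every easy function $\cC^r\to D$ is a product of moderately many elementary functions.
\end{lemma}

\begin{proof}
For $v$ in a simple factor $T_1$ and a predicate $\phi$, let $v^\phi$ be $v$ where $\phi$ holds and $1$ elsewhere. We first treat these functions.

Let $\phi$ be an input bit $gyg^{-1}=y'$. Unless it is false on all of $\cC$, there is $j$ such that $\xi=g^{j+1}yg^{-j-1}$ and $\xi'=g^jy'g^{-j}$ lie in $Y_1=Y\cap T_1$ for all $g\in\cC$. The bit says that $\xi=\xi'$. By (G4), the constants in $Y_1$ and the two projections generate the group of all functions $Y_1^2\to T_1$: an isomorphism linking two coordinates would fix the constants, and the projections distinguish the coordinates. By (G3), $v^\phi$ is a product of moderately many elementary functions.

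Next, $v^{\neg\phi}=v\,(v^{-1})^\phi$. Writing $v=[v_1,v_2]$ by (G1), we also have $v^{\phi\wedge\psi}=[v_1^\phi,v_2^\psi]$. Induction on the depth settles $v^\phi$ for all easy $\phi$.

It remains to write a variable element $\mu$ of a factor as a product of moderately many terms $v^{\phi}$, with fixed $v$ and with $\phi$ an easy predicate of $\mu$. In the small case, take one term for each possible value. In the large case, note that $\mu$ maps $p$ to $q$ exactly when it conjugates every $3$-cycle moving $p$ to one moving $q$. Let $\mu_j$ be obtained by deleting the points greater than $j$ from the cycles of $\mu$, and multiplying by $(1\,2)$ if the result is odd. This is an easy function of $\mu$, with $\mu_m=\mu$ and $\mu_2=1$. Each $\mu_j\mu_{j-1}^{-1}$ is a product of at most two transpositions, so we may take one term for each of its possible values.
\end{proof}

\begin{lemma}\label{l:program}
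Let $\cC=Dx$ be transitive and let $f:\cC^r\to D$ be easy. For every $N$ beyond a moderate bound, there are $h_1,\dots,h_N\in D$ such that
\[
h_1g_{i_1}\cdots h_Ng_{i_N}=f(g_1,\dots,g_r)\,x^N\qquad\text{on }\cC^r.
\]
The indices $i_t$ depend only on $n$, $r$, $N$ and the bound on the depth of $f$.
\end{lemma}

\begin{proof}
First let $r=1$. The function $f(g)x^Ng^{-N}$ takes values in $D$ and is easy, with depth independent of $N$. So it is a product of elementary functions whose number $R$ has a moderate bound independent of $N$. Let $N_0$ be given by Lemma \ref{l:transport}. Apply that lemma to each of these functions, lowering the exponent $j$ of the $t$-th one by $(t-1)N_0$. The concatenation has the value $f(g)x^Ng^{-N}g^{RN_0}$. Append $g^{N-RN_0}$.

In general, write $f$ as a product of elementary functions. Inserting trivial functions, we may assume that their number is a prescribed multiple of $r$ and that they read the variables in cyclic order. Apply the case $r=1$ to each of them, after conjugating it by the inverse of the power of $x$ accumulated to its left. Give all these products one prescribed length, except for the last, which completes the length to $N$.
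\end{proof}

\subsection{Models}
The constants $h_t$ must in turn be produced by words. A \hlt{model} is a triple $X=(x,c_1x,c_2x)$ in a transitive coset of some $D$, such that the conjugates of $c_1,c_2$ by the powers of $x$ generate $D$. Its size is $|D|$, and we put $c_0=1$. Models are considered up to isomorphisms of $D$, and membership in a set of models is understood in this sense. If $\ell$ is prime to $|\Aut D|$, then
\[
X^{(\ell)}=(x^\ell,c_1x^\ell,c_2x^\ell)
\]
is again a model. The prime divisors of $|\Aut D|$ are at most $|Y|$, hence moderate.

\begin{lemma}\label{l:simul}
Let $\cX$ be a set of moderately many models. There is a moderate $L>n^2$, depending only on the bound for $|\cX|$, with the following properties.
\begin{enumerate}
\item[(i)] For any elements $e_X\in D_X$, $X\in\cX$, some word of length $L$ in three letters has the value $e_Xx^L$ at each $X\in\cX$.
\item[(ii)] Let $d\ge1$ with $L+d$ prime, and let $f_X:(Dx^d)^r\to D$ be easy, for $X\in\cX$. For every $N$ beyond a moderate bound independent of $d$, there are words $w_1,\dots,w_N$ of length $L$ such that, for all $X\in\cX$ and $g_i\in Dx^d$,
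\[
w_1(X)g_{i_1}\cdots w_N(X)g_{i_N}=f_X(g_1,\dots,g_r)\,x^{N(L+d)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E=\prod_{X\in\cX}D_X$, and define $x,c_1,c_2$ coordinatewise. The conjugates of $c_1,c_2$ by the powers of $x$ generate a subgroup which maps onto each $D_X$. If it were proper, then by (G4) two simple factors would be linked by an isomorphism, and they would belong to different models. Conjugating by $x$ would link all factors of these two models, and the models would be isomorphic. So the subgroup is $E$, and (i) follows from (G3) and Lemma \ref{l:mix}.

For (ii), apply Lemma \ref{l:program} in each model to the variables $x^Lg_i$, which range over a transitive coset. Then use (i) to produce the elements $h_tx^L$.
\end{proof}

The following lemma plays the role of the commutator in \cite{KT}. It recovers a model from two triples, of which one may be arbitrary.

\begin{lemma}\label{l:merge}
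Let $\cX,\cX'$ be sets of moderately many models, each model in $\cX$ being at least as large as each model in $\cX'$. For every prime $\ell$ beyond a moderate bound, there are words $\Phi_0,\Phi_1,\Phi_2$ of length $\ell$ in six letters with the following property. For any triples $X,X'$ lying in a common coset of some $D$,
\[
(\Phi_0,\Phi_1,\Phi_2)(X,X')=
\begin{cases}
X^{(\ell)}&\text{if }X\in\cX,\\
X'^{(\ell)}&\text{if }X\notin\cX\text{ and }X'\in\cX'.
\end{cases}
\]
\end{lemma}

\begin{proof}
Write $X=(X_0,X_1,X_2)$ and $X'=(X'_0,X'_1,X'_2)$. Take $L$ as in Lemma \ref{l:simul}, for both sets.

\step{Step 1: cancellation}
Apply Lemma \ref{l:simul}(ii) to $\cX$ and $f_X(g)=g^{-1}x^d$. For each $d$ with $L+d$ prime, we get a word $J_d(X;g)$ such that
\begin{equation}\label{eq:cancel}
g\,J_d(X;g)=x^{d+N(L+d)}\qquad\text{for }X\in\cX,\ g\in Dx^d.
\end{equation}
We choose $N$ moderate and independent of $d$, with $N+1$ a prime dividing no $|\Aut D|$.

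\step{Step 2: tests}
We construct moderately many \hlt{tests} $p=p'$, where $p,p'$ are words of equal moderate length in the six letters. All of them will hold if $X\in\cX$, and one of them will fail if $X\notin\cX$ and $X'\in\cX'$.

Let $E,x,c_1,c_2$ be formed from $\cX$ as in the previous proof, and let $Y_E\subset E$ be the union of the sets $Y$. The relations of bounded length among the elements of $Y_E$ present $E$. Indeed, they include the commutation of different factors and the multiplication tables of the small factors. For a large factor, they include Carmichael's defining relations $y_i^3=(y_iy_j)^2=1$, $i\ne j$, for $y_i=(i,m-1,m)$ \cite[\S6.3]{CM}, and an expression of every $3$-cycle in the $y_i$.

For $y\in Y_E$, let $w_y$ be a word of length $L$ with the value $yx^L$ on $\cX$. For an arbitrary triple $X$ in a coset of $D$, put $\hat y=w_y(X)X_0^{-L}\in D$. The first tests are
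\[
X_0\,w_y(X)=w_{xyx^{-1}}(X)\,X_0\qquad(y\in Y_E).
\]
They say that $X_0\hat yX_0^{-1}=\widehat{xyx^{-1}}$. When they hold,
\[
\hat y_1\cdots\hat y_s\,X_0^{sL}=w_{y'_1}(X)\cdots w_{y'_s}(X),\qquad\text{where }y'_t=x^{-(t-1)L}y_tx^{(t-1)L}.
\]
For each defining relator $y_1\cdots y_s$, we test that the right side equals $X_0^{sL}$. For $j=1,2$ and an expression $c_j=y_1\cdots y_s$ of moderate positive length, we test that it equals $X_jX_0^{sL-1}$.

These tests hold for $X\in\cX$. Conversely, if they hold, then $y\mapsto\hat y$ extends to a homomorphism $E\to D$ which intertwines $x$ and $X_0$ and sends $c_j$ to $X_jX_0^{-1}$. Its kernel is normal and $x$-invariant, so it is the product of the groups of some of the models. If $X'\in\cX'$, the assumption on sizes leaves two possibilities. Either the homomorphism maps the group of one model isomorphically onto $D$, and $X\in\cX$; or it is trivial, and $X_0=X_1=X_2$.

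To exclude the latter, fix a moderate $d_1$ with $L+d_1$ prime, put $g_j=X'_jX_0'^{\,d_1-1}$, and test that $g_jJ_{d_1}(X;g_j)$ is the same for $j=0,1,2$. This holds for $X\in\cX$, by \eqref{eq:cancel}. If $X_0=X_1=X_2$, then $X_0^L\,gJ_{d_1}(X;g)=(X_0^Lg)^{N+1}$ is an injective function of $g$. The $g_j$ are not all equal when $X'$ is a model, so a test fails.

By appending letters to both sides, give all test words a common moderate length $d_0$, with $L+d_0$ prime.

\step{Step 3: correction}
Let $d$ be such that $L+d$ is prime, and let $\ell\ge d+N(L+d)+L$. Follow $J_d$ by a power of $X_0$ and by a word of length $L$ from Lemma \ref{l:simul}(i). This gives words $R_j(X;g)$, of length $\ell-d$ when $g$ is given the length $d$, such that
\begin{equation}\label{eq:R}
g\,R_j(X;g)=c_jx^\ell\qquad\text{for }X\in\cX,\ g\in Dx^d.
\end{equation}
For $X'=(x',c'_1x',c'_2x')\in\cX'$, we define a function whose arguments, all in $Dx'^{d_0}$, stand for the two sides of each test and for the three elements $X_ix'^{\,d_0-1}$. Its value is $1$ if the two sides of each test agree, and otherwise it is
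\[
c'_jx'^\ell\,R_j(X;x'^d)^{-1}\,x'^{-d}\in D.
\]
It is easy, with depth independent of $d$ and $\ell$, because $R_j$ consists of one power and $N(L+1)+L$ other letters.

Apply Lemma \ref{l:simul}(ii) to these functions, and substitute the test words and the words $X_iX_0'^{\,d_0-1}$ for the arguments. We get a word $W_j$ in six letters, of a moderate length which does not depend on $d$ or $\ell$. We may therefore fix a moderate $d$ exceeding this length, and pad $W_j$ with $X'_0$ to the length $d$. Let $W_j^0$ be the word obtained in the same way, but with $p$ substituted for both sides of each test $p=p'$. Put
\[
\Phi_j=W_j\,R_j(X;W_j^0).
\]
If $X\in\cX$, all tests hold, so $W_j$ and $W_j^0$ have the same value, and $\Phi_j=c_jx^\ell$ by \eqref{eq:R}. If $X\notin\cX$ and $X'\in\cX'$, then $W^0_j=x'^d$, and $W_j=c'_jx'^\ell R_j(X;x'^d)^{-1}$ because a test fails. So $\Phi_j=c'_jx'^\ell$.
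\end{proof}

\begin{corollary}\label{c:tree}
Let $X_1,\dots,X_r$ be a list of moderately many models. There are three words in $3r$ letters, of a common moderate length $\ell^*$, with the following property. Given $r$ triples in a common coset of some $D$, of which the $i$-th is isomorphic to $X_i$ for at least one $i$, the values of these words form a model isomorphic to one of the $X_j^{(\ell^*)}$.
\end{corollary}

\begin{proof}
Repeat entries so that $r$ is a power of $2$, and sort the list by decreasing size. Apply Lemma \ref{l:merge} along a balanced binary tree. At height $h$, the sets consist of the models $X_i^{(\ell^h)}$ for the leaves below. They have at most $r$ elements, so one moderate prime $\ell$ serves at all vertices. Then $\ell^*=\ell^{\log_2r}$ is moderate.
\end{proof}

A \hlt{generating tuple} for $D$ is a tuple $(z_0,\dots,z_r)$ in one transitive coset, such that the elements $z_iz_0^{-1}$ generate $D$.

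\begin{proposition}\label{pr:semisimple}
For moderate $r\ge2$, there are two distinct words of the same moderate length which agree on all generating tuples $(z_0,\dots,z_r)$, for all $D$.
\end{proposition}

\begin{proof}
The logarithm of the number of generating tuples is moderate. So if a random triple of words succeeds on each tuple with a probability whose inverse is moderate, then some list of moderately many triples contains a successful one for every tuple. We use this twice.

For each admissible $T$, fix generators $c_1,c_2$. For large $T=\Alt_m$, take $c_1=(m-2,m-1,m)$ and $c_2=(1,2,\dots,m')$, where $m'\in\{m-1,m\}$ is odd.

\step{Step 1: tuples inside $T$}
Fix $T$, and consider the generating tuples contained in $T$ itself. Let $g_0,g_1,g_2$ be independent random words of equal length. If $T$ is small, their values are $1,c_1,c_2$ with probability at least $(2K)^{-3}$. If $T$ is large, choose $e\in\{m'-4,m'-8\}$ prime to $3$; it is odd and prime to $m'$. With probability $n^{-O(1)}$, $g_0$ is an $e$-cycle, $g_1$ is a disjoint product of an $e$-cycle and a $3$-cycle, $g_2$ is an $m'$-cycle, and the $3$-cycle is placed so that $(g_0^e,g_1^e,g_2^e)$ is isomorphic to $(1,c_1,c_2)$.

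By Corollary \ref{c:tree}, there is a triple $\Psi_T$ of words of equal moderate length whose value at every such tuple is isomorphic to the model $(1,c_1,c_2)$.

\step{Step 2: tuples for $D=T^k$}
Words of length divisible by $o=k\,|\operatorname{Out}T|$ have values in $D$. The elements $z_iz_0^{o-1}$ project to a generating tuple inside each factor. Substituting them in $\Psi_T$ thus gives, in each factor, a copy of $(1,c_1,c_2)$.

Let $T_0<T$ be trivial if $T$ is small, and a point stabilizer if $T$ is large. Let $(b_0,b_1,b_2)$ be $(1,c_1,c_2)$ in the first case and $(1,c_1,c_1)$ in the second. Put $t=\lceil\log_22k\rceil$. By Lemma \ref{l:simul}(ii) for the single model $(1,c_1,c_2)$, there are words computing the functions of $g_1,\dots,g_t\in T$ which equal $b_j$ if all $g_i$ lie in $T_0$, and $1$ otherwise. Use the same $N$ for $j=0,1,2$. Substitute the above triple for the model, and independent random words of a common length divisible by $o$ for the $g_i$.

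For uniform $g_i\in D$, the condition holds in the different factors independently, each time with probability $q=[T:T_0]^{-t}\le1/(2k)$. For our random words, it therefore holds in the first factor alone with probability at least $2^{-t-1}q$, whose inverse is moderate. In this event the three values are $b_0,b_1,b_2$, for a suitable identification of the first factor with $T$.

Append to all three words one further random word, bringing their length to a moderate prime $\ell_0>n^2$ which is the same for all $D$. Its value $x$ ranges over a transitive coset. The isomorphism type of $(x,b_1x,b_2x)$ is determined by $T$, $k$ and the automorphism that $x^k$ induces on the first factor. For uniform $x$, this automorphism is uniform in a coset of $T$.

If $T$ is small, the triple is always a model, of one of at most $K^2$ types. If $T$ is large, then with probability $n^{-O(1)}$ the pair formed by this automorphism and $c_1$ is conjugate in $\operatorname S_m$ to $((1,\dots,m),c_1)$ or to $((1,\dots,m-1),c_1)$, according to the parity of the coset. Both cases give models.

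\step{Step 3: all groups at once}
We now have moderately many triples of words of length $\ell_0$, and moderately many models, such that on each generating tuple one of the triples evaluates to one of the models. Apply Corollary \ref{c:tree} to the list of all pairs consisting of one triple and one model. We obtain three words of equal moderate length whose value always lies in a fixed set $\cX$ of moderately many models. These words are pairwise distinct, since their values are distinct when $D=\Alt_5$.

Finally, take a moderate $N$ with $3^N>\prod_{X\in\cX}|D_X|$. Two distinct words of length $N$ in three letters agree on all of $\cX$. Substitute our three words in them.
\end{proof}

\subsection{The symmetric group}

\begin{theorem}\label{thm:Sn}
The group $\Sn$ satisfies a nontrivial semigroup identity of length $\exp((\ln n)^{O(1)})$.
\end{theorem}

\begin{proof}
It suffices to find two words which agree on every pair generating a transitive group $G$ of degree at most $n$.

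Take a maximal chain of $G$-invariant partitions; it has at most $\log_2n$ steps. For two consecutive partitions, the stabilizer of a block of the coarser one induces a primitive group $P$ on the finer blocks inside it. Transport a chief series of $P$ to all coarse blocks by $G$. For each of its terms, take the elements of $G$ which fix every coarse block and induce in each an element of that term. By (G2), these subgroups form a normal series $G=G_0\ge\dots\ge G_h=1$, with $h=O(\ln^3n)$.

Each quotient $G_j/G_{j+1}$ embeds in a product of copies of a chief factor $F$, indexed by the coarse blocks. Its projections are $P$-invariant, hence trivial or onto. So either $F$ is elementary abelian of order at most $K$, or $G_j/G_{j+1}$ is a product of admissible groups, at most $\log_2|G|\le n^2$ in number.

Let $u,v$ be distinct words of equal length which agree modulo $G_j$, for all generating pairs, and put $d=vu^{-1}$. We describe two operations on $u,v$. Each preserves distinctness, equality of lengths, and agreement modulo any normal subgroup, and multiplies the length by at most a fixed moderate factor. The first gives agreement modulo $G_{j+1}$ when $F$ is abelian, and the second when it is not. Applying both $O(\ln^3n)$ times, starting from $a,b$, proves the theorem.

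\step{Case I: $F$ is abelian}
By the pigeonhole principle, there are distinct $q,q'\in\{a,b\}^N$, with $N$ moderate, which have equally many letters $b$ in each residue class of positions, for each modulus up to $nK$. We have
\[
q[u,v]=\Big(\prod_{t\,:\,q_t=b}u^tdu^{-t}\Big)u^N,
\]
with positions numbered from $0$. A power $u^c$ with $c\le n$ fixes a given block and acts on its copy of $F$ by an automorphism of order at most $K$. So the coordinate of $u^tdu^{-t}$ at this block is periodic in $t$, with period at most $nK$. Hence $q[u,v]$ and $q'[u,v]$ agree modulo $G_{j+1}$.

\step{Case II: $F$ is nonabelian}
Let $r=n^8$. Let $g_1,\dots,g_r$ be independent random words in $a,b$, given by (G3) and Lemma \ref{l:mix} with $\alpha=1$. Put $z_0=g_1u\,g_2u\cdots g_ru$, and let $z_i$ be obtained by replacing the $i$-th displayed $u$ by $v$. Then $z_iz_0^{-1}$ is the conjugate of $d$ by $g_1u\cdots g_{i-1}u\,g_i$.

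Let $E$ be the normal closure of $d$ in $G/G_{j+1}$. It is generated by at most $n^2$ conjugates of $d$, and no conjugate of this generating set lies in a proper subgroup of $E$. So a uniform conjugate of $d$ avoids a given proper subgroup with probability at least $n^{-2}$. Whatever the earlier choices, $z_iz_0^{-1}$ avoids it with probability at least $n^{-2}/2$. Therefore these elements fail to generate $E$ with probability at most $n^2e^{-n^4/2}$, and one choice of the $g_i$ works for all pairs.

The group $E$ is a product of some of the simple factors of $G_j/G_{j+1}$. Each orbit of $z_0$ on its factors forms a group $D$, for which the $z_i$ induce a generating tuple. Substitute the $z_i$ in the two words of Proposition \ref{pr:semisimple}. Modulo $G_{j+1}$, the quotient of the two values lies in $E$ and centralizes each $D$, so it is trivial.
\end{proof}

\section{Semigroup identities of Boolean and tropical matrices}\label{sec:id}

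One more lemma leads from permutations to Hall matrices.

\begin{lemma}\label{l:hall}
Let $\sid uv$ be an identity of $\Sn$, and put $w=(u^{n^2}v^{n^2})^n$. Then Hall matrices of size at most $n$ satisfy $\sid{wu}{wv}$.
\end{lemma}

\begin{proof}
The values $U,V$ of $u,v$ contain a common permutation matrix $\pi$. For $X_i\in\{U,V\}$,
\[
X_0\cdots X_{k-1}=\Big(\prod_{i<k}\pi^iX_i\pi^{-i-1}\Big)\pi^k.
\]
Each factor in the parentheses contains the identity matrix and is contained in $R=\bigvee_i\pi^i(U\vee V)\pi^{-i-1}$. An entry of $\pi^iU\pi^{-i-1}$ or of $\pi^iV\pi^{-i-1}$ recurs with a period at most $n^2$ in $i$. So the factors coming from one copy of $u^{n^2}v^{n^2}$ have a product containing $R$. Since $R^n$ is the transitive closure of $R$, both sides of the identity equal $R^n\pi^{2n^3+1}$.
\end{proof}

The following transfer principle does not depend on Section \ref{sec:perm}.

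\begin{proposition}\label{pr:transfer}
If $\Sn$ satisfies an identity with both sides of length $\ell$, then $\Mn(\Bool)$ satisfies one of length at most $\ell\,e^{O(\ln^4n)}$.
\end{proposition}

\begin{proof}
Let $\sid qr$ be the identity from Lemma \ref{l:hall}, and let $\omega$ be as in Theorem \ref{thm:Hall}. Writing $\omega\ev AB=PQ$ and regrouping the factors as in \cite{Shitov}, we get
\[
\big(\omega\,q[a\omega,b\omega]\big)\ev AB=P\,\big(q\ev{QAP}{QBP}\big)\,Q,
\]
and likewise for $r$. So $\Mn(\Bool)$ satisfies $\sid{\omega\,q[a\omega,b\omega]}{\omega\,r[a\omega,b\omega]}$.
\end{proof}

Combining Proposition \ref{pr:transfer} with Theorem \ref{thm:Sn} gives our main result.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that $\Mn(\Bool)$ satisfies a nontrivial semigroup identity of length at most $\exp((\ln n)^C)$, for all large $n$.
\end{theorem}

\begin{corollary}\label{cor:sep}
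There is $c>0$ such that, for all large $m$, some two distinct binary words of length $m$ are not separated by any automaton, deterministic or not, with at most $\exp((\ln m)^c)$ states.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} with $n=\lfloor\exp((\ln m)^{1/C})\rfloor$, and append a common suffix to reach the length $m$.
\end{proof}

We finally return to weights.

\begin{theorem}\label{thm:trop}
There is a nontrivial identity of length $\exp((\ln n)^{O(1)})$ that holds for every pair $A,B\in\Mn(\Trop)$ which is single-valued on cycles.
\end{theorem}

\begin{proof}
Let $\sid uv$ be an identity of $\mathcal M_{n^4}(\Bool)$, of moderate length $\ell$. We first show that
\begin{equation}\label{eq:scc}
\big(u\ev AB\big)_{p,q}=\big(v\ev AB\big)_{p,q}
\end{equation}
whenever $p,q$ lie in the same s.c.c.\ of the labeled digraph of $A,B$. If one side is $-\infty$, so is the other. Otherwise, consider the space of real weightings of the arcs for which all walks from $p$ to $q$ labeled $u$ have one weight, and all those labeled $v$ have one weight. The given weighting belongs to it, as one sees by closing these walks with a fixed walk from $q$ to $p$.

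By Cramer's rule, this space is spanned by integer vectors with entries at most $(2n^2\ell)^{2n^2}$ in absolute value. For such a vector and $k\le n^3$, an automaton with $nk$ nodes records the weight modulo $k$. So the two weights are congruent modulo $\operatorname{lcm}(1,\dots,n^3)=e^{(1+o(1))n^3}$. Their difference is smaller than this number, so they are equal. Now \eqref{eq:scc} follows by linearity.

Put $h=2n^4$. We claim that, for a word containing a factor $z^{2h+1}$, any finite entry is attained by a walk which stays in one s.c.c.\ while reading the central copy of $z$. Take an optimal walk. Within any $n$ consecutive copies of $z$, it has a closed subwalk reading between $1$ and $n$ whole copies. So in the first $n^4$ copies there are $n^2$ disjoint closed subwalks with the same label $z^c$, and in the last $n^4$ copies there are $n^2$ with the same label $z^{c'}$, where $c,c'\le n$. Form $n$ disjoint bundles of these on each side, each bundle reading $cc'$ copies in total.

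Deleting a bundle on one side and doubling a bundle on the other preserves the label and the ends of the walk. By optimality, all bundles have the same weight. Deleting $j$ bundles on the left and doubling $j$ on the right therefore gives an optimal walk. For $0\le j<n$, its central copy is read by the piece of the original walk lying $jcc'<n^3$ copies to the right of the center. The original walk changes s.c.c.\ at most $n-1$ times, so one of these $n$ pieces proves the claim.

Let $y=u^hvu^h$, and consider
\[
\sid{\,y^{2h+1}}{\;y^h\,u^{2h+1}\,y^h\,}.
\]
The two words differ only in their central block, which is $v$ in the first and $u$ in the second. Apply the claim to the first word with $z=y$, and to the second with $z=u$. In either case an optimal walk stays in one s.c.c.\ over the central block. By \eqref{eq:scc}, it can be changed into a walk of at least the same weight for the other word. Hence the two matrices are equal.
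\end{proof}

\begin{remark}
The identities above are obtained by random choices, and we have not tried to optimize the constant $C$. Our argument does not cover arbitrary pairs of tropical matrices: the splicing in Proposition \ref{pr:round} produces walks, but not walks of maximal weight. We do not know whether the whole monoid $\Mn(\Trop)$ satisfies an identity of quasipolynomial length.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BS} L.~Babai and \'A.~Seress, On the diameter of permutation groups, \emph{European J. Combin.} 13 (1992), 231--243.

\bibitem{Bar} D.~A.~Barrington, Bounded-width polynomial-size branching programs recognize exactly those languages in $NC^1$, \emph{J. Comput. System Sci.} 38 (1989), 150--164.

\bibitem{Bathie} G.~Bathie, Separating words with $O(n^{1/4+o(1)})$ states, arXiv:2612.13417.

\bibitem{BKSS} A.~A.~Bulatov, O.~Karpova, A.~M.~Shur and K.~Startsev, Lower bounds on words separation: are there short identities in transformation semigroups?, \emph{Electron. J. Combin.} 24 (2017), P3.35.

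\bibitem{Chase} Z.~Chase, A new upper bound for separating words, arXiv:2007.12097.

\bibitem{CM} H.~S.~M.~Coxeter and W.~O.~J.~Moser, \emph{Generators and Relations for Discrete Groups}, 4th ed., Springer, 1980.

\bibitem{DESW} E.~D.~Demaine, S.~Eisenstat, J.~Shallit and D.~A.~Wilson, Remarks on separating words, \emph{DCFS 2011}, LNCS 6808, 147--157.

\bibitem{Dona} D.~Dona, The diameter of products of finite simple groups, arXiv:1902.06932.

\bibitem{GK} P.~Goral\v c\'ik and V.~Koubek, On discerning words by automata, \emph{ICALP 1986}, LNCS 226, 116--122.

\bibitem{HS} H.~A.~Helfgott and \'A.~Seress, On the diameter of permutation groups, \emph{Ann. of Math.} 179 (2014), 611--658.

\bibitem{HHKK} W.~Howe, G.~Huffman, J.~Kohlmeyer and L.~Kruer, A superlogarithmic lower bound for deterministic word separation, Hexagon preprint 2611.00314v1, 2026.

\bibitem{HZ} W.~M.~Hoza and D.~Zuckerman, Simple optimal hitting sets for small-success RL, \emph{SIAM J. Comput.} 49 (2020), 811--820.

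\bibitem{IM} Z.~Izhakian and G.~Merlet, Semigroup identities of tropical matrices through matrix ranks, arXiv:1806.11028.

\bibitem{KS} O.~Karpova and A.~M.~Shur, Words separation and positive identities in symmetric groups, \emph{J. Autom. Lang. Comb.} 26 (2021), 67--89.

\bibitem{KT} G.~Kozma and A.~Thom, Divisibility and laws in finite simple groups, \emph{Math. Ann.} 364 (2016), 79--95.

\bibitem{LOST} M.~W.~Liebeck, E.~A.~O'Brien, A.~Shalev and P.~H.~Tiep, The Ore conjecture, \emph{J. Eur. Math. Soc.} 12 (2010), 939--1008.

\bibitem{Mar} A.~Mar\'oti, On the orders of primitive groups, \emph{J. Algebra} 258 (2002), 631--640.

\bibitem{MR} W.~D.~Maurer and J.~L.~Rhodes, A property of finite simple non-abelian groups, \emph{Proc. Amer. Math. Soc.} 16 (1965), 552--554.

\bibitem{MNS} G.~Merlet, T.~Nowak and S.~Sergeev, Weak CSR expansions and transience bounds in max-plus algebra, \emph{Linear Algebra Appl.} 461 (2014), 163--199.

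\bibitem{PV} V.~Yu.~Protasov and A.~S.~Voynov, Sets of nonnegative matrices without positive products, \emph{Linear Algebra Appl.} 437 (2012), 749--765.

\bibitem{Shitov} Y.~Shitov, A semigroup identity for tropical $3\times3$ matrices, \emph{Ars Math. Contemp.} 14 (2018), 15--23.

\bibitem{XR} C.~Xu and K.~Regan, An improved lower bound for separating words by permutation automata, arXiv:2610.11098.

\end{thebibliography}

\end{document}
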